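\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\Zh}{\mathbf Z[1/2]}
\newcommand{\cP}{\mathcal P}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\bigjoin}{\mathop{\mbox{\Large$\ast$}}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Fc}{Fc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem*{conjectured*}{Rationality Conjecture}
\newtheorem*{question*}{Question}

\begin{document}

\title[Macroscopically large manifolds of small rational dimension]
{Macroscopically large manifolds with fundamental groups of sublinear rational dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

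\begin{abstract}
For every $n\geq 4$ we construct a closed, oriented, macroscopically large $n$-manifold whose fundamental group is torsion free, hyperbolic, and has rational cohomological dimension at most $2(n+1)^{0.9}$.
Its classifying map kills all cohomology with rational local coefficients in degrees above two, and two is best possible.
This strengthens Marcinkowski's counterexamples to the Dranishnikov rationality conjecture.
It also shows that the ratio of the rational to the integral cohomological dimension of a torsion free hyperbolic group can be arbitrarily small.
The tools are iterated composition of the six-vertex projective plane, systolic pseudomanifolds, localisation and surgery.
\end{abstract}

\maketitle

\section{Introduction}

Call a map defined on a metric space uniformly cobounded if the diameters of its fibres have a common finite bound.

\begin{definition}
A metric space $X$ satisfies $\dim_{mc}X\leq k$ if it admits a continuous, uniformly cobounded map to a simplicial complex of dimension at most $k$.
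A closed $n$-manifold $M$ is \textbf{macroscopically large} if its universal cover, with a lifted Riemannian metric, has $\dim_{mc}\wt M=n$.
\end{definition}

This invariant is due to Gromov \cite{Gr}, who conjectured that $\dim_{mc}\wt M\leq n-2$ whenever $M$ carries a metric of positive scalar curvature (PSC).
A proof of that conjecture is given in the recent preprint \cite{OAI}, which we do not use.
Our concern is how much of macroscopic largeness can be seen with rational coefficients.

Let $M$ be oriented, let $\pi=\pi_1(M)$, and let $f\colon M\to B\pi$ be the classifying map.
One says that $M$ is \textbf{rationally inessential} if $f_*[M]$ vanishes in $H_n(B\pi;\Q)$.
Dranishnikov proposed the following statement, which he had proved when $\pi$ is a duality group (see \cite{Dr14}).

\begin{conjectured*}
No rationally inessential manifold is macroscopically large.
\end{conjectured*}

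Marcinkowski \cite{Ma} found counterexamples in every dimension $n\geq4$.
His theorem concerns the single class $f_*[M]$, and his groups are still rationally large.
Indeed, the fundamental group of his manifold $M^n_k$ contains that of a closed aspherical $n$-manifold, so its rational cohomological dimension $\cd_\Q\pi$ is at least $n$.
One could therefore hope that largeness of $M$ forces $\cd_\Q\pi$ to be at least a fixed fraction of $n$.
The known groups are consistent with this.
Bestvina and Mess \cite{BM} gave groups with $\cd_\Q=2$ and $\cd_\Z=3$, whose powers have $\cd_\Q=2k$ and $\cd_\Z=3k$.
We know of no earlier group with a finite classifying space for which $\cd_\Q/\cd_\Z<2/3$.
The closest result is Dranishnikov's construction \cite{Dr07}, in answer to a question of Bestvina, of Markov compacta with rational dimension one and arbitrary covering dimension. It does not produce groups.

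We show that no such fraction exists. Put
$$
\theta=\log5/\log6=0.898\ldots
$$
Our main result (Theorem \ref{main}) gives, for every $n\geq4$, a macroscopically large closed oriented $n$-manifold $M$ with torsion free hyperbolic fundamental group $\pi$ such that
$$
\cd_\Q\pi\leq\min\{n,\,2(n+1)^\theta\},
$$
and such that $f^*\colon H^i(B\pi;N)\to H^i(M;N)$ is zero for every $i\geq3$ and every $\Q\pi$-module $N$.
Both statements hold already over $\Zh$.
The ranges $n\geq4$ and $i\geq3$ are optimal (see \ref{sharp}).
We do not know the optimal bound for $\cd_\Q\pi$, nor whether it can be made independent of $n$.

\medskip

\textbf{Outline of the construction}.
The six-vertex projective plane $P$ is rationally acyclic, so a full subcomplex of $P$ with nonzero reduced rational homology uses at most five vertices.
The mod $2$ fundamental class uses all six.
We substitute $P$ into itself $k$ times.
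The resulting complex $A$ has mod $2$ homology in a degree of order $6^k$, while all its links have rational homology only in degrees $O(5^k)$.
This way of amplifying a gap is borrowed from the theory of Boolean functions (see Kushilevitz's example in \cite{NW}).
The complex $A$ is not flag, and subdividing it would spoil its links, so the right angled reflection trick of \cite{Ma} is not available.
Instead we glue copies of the cone over $A$ following the chambers of a pseudomanifold of Januszkiewicz and \'Swi\k{a}tkowski.
The result is aspherical and carries a homology class of order two which, as in \cite{Ma}, is detected inside a single cone.
Finally we lift this class to a space which is $2$-dimensional away from the prime $2$, and represent it there by a manifold.

\section{Preliminaries}

We write $\Z_p=\Z/p\Z$, and $\beta\colon H_{i+1}(-;\Z_2)\to H_i(-;\Z)$ for the Bockstein homomorphism.
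For a commutative ring $R$, the number $\cd_R\pi$ is the supremum of those $i$ for which $H^i(\pi;N)\neq0$ for some $R\pi$-module $N$.
Thus $\cd_\Q\pi\leq\cd_{\Zh}\pi$.

\subsection{A homological test for largeness}

Let $X$ be a finite connected simplicial complex.
Sending a simplex to the sum of all its lifts defines a homomorphism
$ec\colon H_*(X;\Z)\to H^{lf}_*(\wt X;\Z)$
to the locally finite homology of the universal cover.

\begin{theorem}[Dranishnikov \cite{Dr13,Dr14}, see also {\cite[Th.~1]{Ma}}]\label{test}
Let $M$ be a closed oriented $n$-manifold with classifying map $f\colon M\to X$, where $X=B\pi_1(M)$ is a finite simplicial complex.
Then $M$ is macroscopically large exactly when $ec(f_*[M])\neq0$.
\end{theorem}

\subsection{Leray numbers}

\subsubsection{Basic definitions}
A complex $A$ on a finite set $V$ is a family of subsets of $V$ which contains $\emptyset$ and is closed under passing to subsets.
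We allow elements of $V$ which are not vertices of $A$.
The complex $\{\emptyset\}$ is the $(-1)$-sphere: its realisation is empty and its reduced homology lies in degree $-1$.
For $W\subset V$ let $A[W]=\{\sigma\in A:\sigma\subset W\}$, and let $\Delta^W$ be the full simplex on $W$.
The \textbf{Leray number} of $A$ over a field $\F$ is
$$
\lambda_\F(A)=\max\{j:\wt H_{j-1}(A[W];\F)\neq0\text{ for some }W\subset V\}.
$$
It is well known that this number controls the links. We need the following form of that fact.

\begin{lemma}\label{links}
Let $R$ be $\Z$ or $\Z[1/p]$. Assume that $\lambda_{\Z_q}(A)\leq d$ for every prime $q$ which is not invertible in $R$.
Then $\wt H^j(\lk_A\sigma;N)=0$ for all $j\geq d$, all $\sigma\in A$ (including $\emptyset$) and all $R$-modules $N$.
\end{lemma}

\begin{proof}
Let $v$ be a vertex and let $W\subset V\setminus\{v\}$.
The complex $A[W\cup\{v\}]$ is obtained from $A[W]$ by coning off $(\lk_Av)[W]$, so there is an exact sequence
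$$
\wt H_{j+1}(A[W\cup\{v\}];\F)\to\wt H_j((\lk_Av)[W];\F)\to\wt H_j(A[W];\F).
$$
Hence $\lambda_\F(\lk_Av)\leq\lambda_\F(A)$, and by induction the same holds for $L=\lk_A\sigma$.
In particular $\wt H_j(L;\Z_q)=0$ for $j\geq d$ and all $q$ as in the statement.
By universal coefficients, the finitely generated $R$-module $\wt H_j(L;R)$ is zero for $j\geq d$ and free for $j=d-1$.
A second application of universal coefficients finishes the proof.
\end{proof}

\subsubsection{Composition}
Let $K$ be a complex on $\{1,\ldots,r\}$ and let $B_1,\ldots,B_r$ be complexes on disjoint nonempty sets $V_1,\ldots,V_r$.
Their \textbf{composition} is the complex on $V=V_1\sqcup\dots\sqcup V_r$ given by
$$
K(B_1,\ldots,B_r)=\big\{\sigma\subset V:\ \{i:\sigma\cap V_i\notin B_i\}\in K\big\}.
$$
This operation and the next lemma can be found in the work of Ayzenberg \cite{Ay}. We include the short proof.

\begin{lemma}\label{comp}
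Let $W\subset V$, $W_i=W\cap V_i$ and $T=\{i:W_i\neq\emptyset\}$. Then
$$
K(B_1,\ldots,B_r)[W]\ \simeq\ K[T]*\bigjoin_{i\in T}B_i[W_i].
$$
\end{lemma}

\begin{proof}
By definition the left hand side equals
$$
\bigcup_{\tau\in K[T]}\Big(\bigjoin_{i\in\tau}\Delta^{W_i}\Big)*\Big(\bigjoin_{i\in T\setminus\tau}B_i[W_i]\Big).
$$
For $i\in T$, both $\Delta^{W_i}$ and the cone $\{i\}*B_i[W_i]$ are contractible complexes containing $B_i[W_i]$.
So they are homotopy equivalent relative to $B_i[W_i]$.
The joins of these equivalences, and of the accompanying homotopies, respect every term of the union.
We may therefore replace each $\Delta^{W_i}$ by the corresponding cone.
The union then becomes the right hand side.
\end{proof}

\subsection{Large simplicial complexes}

A simplicial complex is \textbf{$k$-large} if it is flag and has no full cycle of length $\ell$ with $4\leq\ell<k$.
This property passes to full subcomplexes, and in particular to links.
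A connected, simply connected complex in which the links of all nonempty simplices are $k$-large is called $k$-systolic.
A finite dimensional $7$-systolic complex is contractible and has Gromov hyperbolic $1$-skeleton \cite[Th.~4.1 and Th.~2.1]{JS06}.
Applied to universal covers, this gives the following.

\begin{theorem}[Januszkiewicz--\'Swi\k{a}tkowski]\label{systolic}
A finite connected $7$-large complex is aspherical, and its fundamental group is torsion free and hyperbolic.
\end{theorem}

We also need the existence of such complexes in all dimensions.

\begin{theorem}[{\cite[\S19]{JS06}, \cite[\S3]{ABJLMS}}]\label{exist}
Let $p$ be a prime and let $V$ be a finite set with $|V|\geq2$.
There is a nonempty finite $7$-large complex $Y$ with vertices coloured by $V$ such that
\begin{enumerate}
\item every maximal simplex, called a chamber, has exactly one vertex of each colour;
\item every codimension one face of a chamber lies in exactly $p$ chambers.
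\end{enumerate}
\end{theorem}

The cited papers phrase this in terms of simplices of groups.
They construct a $|V|$-dimensional simplex of finite groups with $7$-systolic development, in which the top face has the trivial group and the codimension one faces have $\Z_p$.
The complex $Y$ is the link of a vertex in the development.

Call simplices of a complex $Y$ \textbf{joinable} if their union is a simplex.
The \textbf{face complex} $\Fc(Y)$ has the nonempty simplices of $Y$ as vertices and the joinable families as simplices.
The next lemma is known (see \cite{Ha,JS10}).

\begin{lemma}\label{face}
If $Y$ is $k$-large, then so is $\Fc(Y)$.
\end{lemma}

\begin{proof}
Since $Y$ is flag, a family of pairwise joinable simplices is joinable. So $\Fc(Y)$ is flag.

A full cycle of length $\ell\geq4$ in $\Fc(Y)$ is a cyclic sequence $\rho_1,\ldots,\rho_\ell$ in which two terms with different indices are joinable exactly when they are consecutive.
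(This condition forces the terms to be distinct.)
Suppose that there is such a cycle with $\ell<k$, and choose one with $\sum|\rho_i|$ minimal.
If all the $\rho_i$ are vertices, we have a full cycle in $Y$, which is impossible.
So we may assume that $|\rho_1|>1$.
As $Y$ is flag, some vertex $v\in\rho_1$ is not joinable with $\rho_3$.
It is joinable with $\rho_2$ and with $\rho_\ell$.
Let $j\geq4$ be the least index greater than $3$ such that $v$ is joinable with $\rho_j$.
Then $\{v\},\rho_2,\ldots,\rho_j$ is a full cycle, and this contradicts minimality.
\end{proof}

\subsection{Surgery}

\begin{lemma}\label{surgery}
Let $E$ be a connected CW complex with finitely presented fundamental group.
Let $n\geq4$, and let $\gamma\in H_n(E;\Z)$ satisfy $2\gamma=0$.
Then there are a closed connected oriented smooth $n$-manifold $M$ and a map $g\colon M\to E$ such that $g_*[M]=\gamma$ and $\pi_1(g)$ is an isomorphism.
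\end{lemma}

\begin{proof}
Every integral homology class has an odd multiple which is the image of the fundamental class of a closed oriented smooth manifold \cite[\S15]{CF}.
An odd multiple of $\gamma$ equals $\gamma$.
Now we argue as in \cite[Lemma 4]{Ma}.
Surgeries on $0$-spheres make the manifold connected and the map surjective on $\pi_1$.
The kernel is then normally generated by finitely many elements.
They are represented by disjoint embedded circles, whose normal bundles are trivial by orientability.
Since $n\geq4$, surgeries on these circles kill exactly the kernel.
The trace of each surgery is an oriented bordism over $E$, so the homology class is unchanged.
\end{proof}

\section{Counterexamples}

\subsection{The construction}\label{construction}

The first two steps depend on an integer $m$.
In the third step we take $m=n+1$ and obtain a manifold $M^n$.

\subsubsection{Step 1: The complex $A_m$}
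Let $P$ be the six-vertex triangulation of the real projective plane.
For $m=0,1,2$ let $A_m$ consist of the proper subsets of an $(m+1)$-element set, so that $A_m$ is an $(m-1)$-sphere.
For $m\geq3$ write
$$
m-3=m_1+\dots+m_6,\qquad m_i\geq0,\quad|m_i-m_j|\leq1,
$$
and put
$$
A_m=P(A_{m_1},\ldots,A_{m_6}).
$$
By Lemma \ref{comp}, $A_m\simeq P*A_{m_1}*\dots*A_{m_6}$.
By induction, $A_m$ is homotopy equivalent to an $(m-1)$-dimensional join of spheres and projective planes.
If $m\geq3$, at least one factor is a projective plane.
The K\"unneth formula gives $\wt H_{m-1}(A_m;\Z_2)=\Z_2$.

From now on $m\geq3$.
We fix a mod $2$ cycle $a$ in the barycentric subdivision of $A_m$ which represents the generator of this group.

\subsubsection{Step 2: Gluing cones}
Let $V$ be the set on which $A=A_m$ is defined.
Note that $V\notin A$, because $A$ is not contractible.
Let $Y$ be given by Theorem \ref{exist} for $V$ and $p=2$.
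For a simplex $\rho$ of $Y$, let $c(\rho)\subset V$ be the set of colours which do \emph{not} occur in $\rho$.
Consider the poset
$$
\cP=\{\rho\in Y:c(\rho)\in A\},
$$
ordered by inclusion.
It contains every chamber, it does not contain $\emptyset$, and it is closed under passing to larger simplices of $Y$.
Let $X=X_m$ be a connected component of the order complex $|\cP|$, and let $\Gamma_m=\pi_1(X_m)$.

For $\rho\in\cP$ put $K_\rho=|\cP_{\leq\rho}|$ and $\partial K_\rho=|\cP_{<\rho}|$, so that $K_\rho$ is the cone over $\partial K_\rho$.
The map $c$ is an order reversing bijection from $\cP_{<\rho}$ onto $\{\sigma\in A:\sigma\supsetneq c(\rho)\}$.
Therefore
\begin{equation}\label{block}
\partial K_\rho\text{ is the barycentric subdivision of }\lk_Ac(\rho).
\end{equation}
In particular, if $\rho$ is a chamber, then $K_\rho$ is a copy of the cone over $A$, and it is the closed star of the vertex $\rho$ in $|\cP|$.
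Let $a_\rho$ be the copy of $a$ in $\partial K_\rho$, and let
$$
z=\sum_\rho\rho*a_\rho\in C_m(X;\Z_2),
$$
where the sum is over the chambers which are vertices of $X$.

The chain $z$ is a cycle. Indeed, $\partial z=\sum_\rho a_\rho$.
Fix a simplex $s=(\sigma_0\subset\dots\subset\sigma_{m-1})$ of $a$ and a colour $v\in\sigma_0$.
Pair each chamber with the other chamber containing its codimension one face without the colour $v$.
That face belongs to $\cP$, so paired chambers lie in the same component.
They have the same face with missing colours $\sigma_i$ for each $i$, so they contain the same copy of $s$.
Thus the copies of $s$ cancel in pairs.
We define
$$
\alpha=\beta[z]\in H_{m-1}(X;\Z).
$$

\subsubsection{Step 3: Localisation and surgery}
Let $n\geq4$, $m=n+1$ and $\Gamma=\Gamma_m$.
The $2$-skeleton $\wt X^{[2]}$ is a simply connected $\Gamma$-space.
We localise it away from $2$ (compare the use of localisation in \cite{Dr07}).
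The localisation of Bousfield and Kan \cite[Ch.~V]{BK} is functorial.
So, after replacing $\wt X^{[2]}$ by the realisation of its singular set, we get an equivariant map $\wt X^{[2]}\to\Phi$ to a simply connected $\Gamma$-complex, which induces an isomorphism
\begin{equation}\label{loc}
\wt H_*(\wt X^{[2]};\Z)\otimes\Zh\cong\wt H_*(\Phi;\Z).
\end{equation}
Let $E=\wt X\times_\Gamma\Phi$, and let $h\colon E\to X$ be the projection.
This is a bundle with fibre $\Phi$, which is simply connected and, by \eqref{loc}, $\Z_2$-acyclic.
Hence $h$ induces isomorphisms on $\pi_1$ and on $H_*(-;\Z_2)$.
The class $\gamma=\beta(h_*^{-1}[z])\in H_n(E;\Z)$ satisfies $2\gamma=0$ and $h_*\gamma=\alpha$.

Let $g\colon M^n\to E$ be given by Lemma \ref{surgery} for $\gamma$, and put $f=hg$.
Then $f\colon M^n\to X$ is an isomorphism on $\pi_1$, and $f_*[M^n]=\alpha$.

\subsection{$M^n$ is macroscopically large and rationally small}

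\begin{lemma}\label{leray}
Let $m\geq3$. Then $\lambda_\F(A_m)\leq m$ for every field $\F$.
If the characteristic of $\F$ is not $2$, then $\lambda_\F(A_m)\leq\min\{m-1,\,2m^\theta\}$.
\end{lemma}

\begin{proof}
Write $\lambda(m)=\lambda_\F(A_m)$, so that $\lambda(m)=m$ for $m\leq2$.
Over a field we have
$$
\wt H_{j-1}(B*B')=\bigoplus_{s+t=j}\wt H_{s-1}(B)\otimes\wt H_{t-1}(B').
$$
So Lemma \ref{comp} bounds $\lambda(m)$ by the maximum of $s+\sum_{i\in T}\lambda(m_i)$ over the pairs $(s,T)$ with $\wt H_{s-1}(P[T];\F)\neq0$.
Since $s\leq3$, induction gives $\lambda(m)\leq m$.

Now let the characteristic be different from $2$.
Then $P$ is acyclic, so only sets with $|T|\leq5$ occur.
A proper subcomplex of a connected closed surface has no second homology, so $s\leq2$.
Hence $\lambda(m)\leq m-1$, and
\begin{equation}\label{rec}
\lambda(m)\leq2+5\max_i\lambda(m_i).
\end{equation}
We claim that
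$$
\lambda(m)+\tfrac12\leq2\big(m-\tfrac25\big)^\theta\qquad\text{for all }m\geq2.
$$
The inequality $m+\frac12\leq2(m-\frac25)^\theta$ holds for $m=2$ and $m=14$, and by concavity it holds in between.
This proves the claim for $m\leq14$.
If $m\geq15$, then $2\leq m_i\leq(m+2)/6$, and so $m_i-\frac25\leq\frac16(m-\frac25)$.
By \eqref{rec}, induction and the equality $6^\theta=5$,
$$
\lambda(m)+\tfrac12\leq5\max_i\big(\lambda(m_i)+\tfrac12\big)
\leq10\cdot6^{-\theta}\big(m-\tfrac25\big)^\theta=2\big(m-\tfrac25\big)^\theta .
$$
\end{proof}

\begin{lemma}\label{aspherical}
The complex $X_m$ is aspherical, and $\Gamma_m$ is torsion free and hyperbolic.
\end{lemma}

\begin{proof}
Cover $|\cP|$ by the subcomplexes $|\cP_{\geq\rho}|$, where $\rho\in\cP$.
If $\rho_1,\ldots,\rho_j$ are not joinable, the corresponding subcomplexes have empty intersection.
Otherwise $\rho=\rho_1\cup\dots\cup\rho_j$ belongs to $\cP$, and the intersection is the cone $|\cP_{\geq\rho}|$.
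By the nerve theorem, $|\cP|$ is homotopy equivalent to the full subcomplex of $\Fc(Y)$ spanned by $\cP$.
This subcomplex is $7$-large by Lemma \ref{face}.
Theorem \ref{systolic} applies to each of its components.
\end{proof}

The next estimate is modelled on Bestvina's computation for Coxeter groups \cite{Be}.
See \cite{CKV} for the relation of that computation to Leray numbers of flag complexes, and \cite{PP} for its extension to other actions with a strict fundamental domain.

\begin{lemma}\label{cd}
We have $\cd_\Z\Gamma_m\leq m$ and $\cd_{\Zh}\Gamma_m\leq\min\{m-1,\,2m^\theta\}$.
\end{lemma}

\begin{proof}
By Lemma \ref{leray}, it suffices to show that $\cd_R\Gamma_m\leq d$ whenever $R$, $d$ and $A=A_m$ satisfy the assumption of Lemma \ref{links}.
Let $N$ be an $R\Gamma_m$-module, viewed as a local system on $X$.
List the vertices $\rho_1,\rho_2,\ldots$ of $X$ so that their dimensions as simplices of $Y$ do not decrease.
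Let $X(t)$ be the full subcomplex on the first $t$ of them.
Then $X(t)$ is obtained from $X(t-1)$ by attaching $K_{\rho_t}$ along $\partial K_{\rho_t}$.
The local system is trivial on the cone $K_{\rho_t}$.
By excision and \eqref{block},
$$
H^i(X(t),X(t-1);N)\cong H^i(K_{\rho_t},\partial K_{\rho_t};N)\cong\wt H^{i-1}(\lk_Ac(\rho_t);N),
$$
with constant coefficients on the right.
By Lemma \ref{links} this group vanishes for $i>d$.
Induction on $t$ gives $H^i(X;N)=0$ for $i>d$, and $X=B\Gamma_m$ by Lemma \ref{aspherical}.
\end{proof}

It remains to see that the torsion class survives in the universal cover.
Here we follow the argument of \cite{Ma}.

\begin{lemma}\label{large}
The class $ec(\alpha)\in H^{lf}_{m-1}(\wt X;\Z)$ is nonzero. Consequently $\cd_\Z\Gamma_m=m$.
\end{lemma}

\begin{proof}
By Step 1, $A=A_m$ is rationally acyclic and has the homotopy type of an $(m-1)$-dimensional complex.
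So $H_{m-1}(A;\Z)$ is both torsion and free, hence zero.
The Bockstein sequence now shows that $\beta[a]\neq0$ in $H_{m-2}(A;\Z)$.

Fix a chamber $\rho$ which is a vertex of $X$.
Its closed star is $K_\rho$, so for any coefficient group $G$ we have a homomorphism
$$
r\colon H_i(X;G)\to H_i(X,X\setminus\{\rho\};G)\cong H_i(K_\rho,\partial K_\rho;G)\cong\wt H_{i-1}(A;G).
$$
These maps commute with $\beta$ up to sign, and $r[z]=[a]$ by the definition of $z$.
Thus $r(\alpha)=\pm\beta[a]\neq0$.

Let $\wt\rho\in\wt X$ be a lift of $\rho$. Its star maps isomorphically onto $K_\rho$.
Discarding all simplices which do not contain $\wt\rho$ defines a chain map $C^{lf}_*(\wt X;\Z)\to C_*(K_\rho,\partial K_\rho;\Z)$.
Its composition with $ec$ induces $r$.
Hence $ec(\alpha)\neq0$.

In particular $[z]\neq0$ in $H_m(X;\Z_2)$, so $\cd_\Z\Gamma_m\geq m$.
Lemma \ref{cd} gives equality.
\end{proof}

We can now prove the main result.

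\begin{theorem}\label{main}
For every $n\geq4$, the closed oriented smooth $n$-manifold $M^n$ and its fundamental group $\pi$ have the following properties.
\begin{enumerate}
\item $M^n$ is macroscopically large.
\item The group $\pi$ is torsion free and hyperbolic, $\cd_\Z\pi=n+1$, and
$$
\cd_\Q\pi\leq\cd_{\Zh}\pi\leq\min\{n,\,2(n+1)^\theta\},\qquad\theta=\log5/\log6 .
$$
\item The classifying map induces the zero homomorphism $H^i(B\pi;N)\to H^i(M^n;N)$ for every $i\geq3$ and every $\Zh\pi$-module $N$.
In particular, $M^n$ is rationally inessential.
\end{enumerate}
\end{theorem}

\begin{proof}
By Step 3 and Lemma \ref{aspherical}, we have $\pi=\Gamma_{n+1}$, the map $f\colon M^n\to X$ is the classifying map, and $f_*[M^n]=\alpha$.
So (1) follows from Lemma \ref{large} and Theorem \ref{test}.
Part (2) is contained in Lemmas \ref{aspherical}, \ref{cd} and \ref{large}.

For (3), consider the map of bundles over $X$
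$$
\wt X\times_\pi\wt X^{[2]}\longrightarrow\wt X\times_\pi\Phi=E .
$$
By \eqref{loc} it is a $\Zh$-homology equivalence on fibres.
So it is an isomorphism on the cohomology of the fibres with coefficients in $N$.
By the Serre spectral sequence, it is an isomorphism on the cohomology of the total spaces with local coefficients $N$.
Since $\wt X$ is contractible and $\pi$ acts freely on $\wt X^{[2]}$, the space on the left is homotopy equivalent to $X^{[2]}$.
Therefore $H^i(E;N)=0$ for $i\geq3$.
As $f$ factors through $E$, the homomorphism $f^*$ vanishes in these degrees.
The case $i=n$, $N=\Q$ says that $M^n$ is rationally inessential.
\end{proof}

\subsection{Sharpness and PSC metrics}\label{sharp}

If $\pi_1(M)$ is virtually free, then $\dim_{mc}\wt M\leq1$.
Indeed, a finite cover of $M$ has a classifying map to a finite graph, and its lift is a uniformly cobounded map to a tree.
This has two consequences.

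First, the degree $3$ in Theorem \ref{main}(3) cannot be lowered, even for $\Q\pi$-modules.
For any closed $M$, the space $B\pi$ is obtained from $M$ by attaching cells of dimension at least $3$, so $f^*$ is injective on $H^2$.
If it vanishes there for all $\Q\pi$-modules, then $\cd_\Q\pi\leq1$.
By Dunwoody's theorem \cite{Du} the group $\pi$ is then virtually free, and $\dim_{mc}\wt M\leq1$.

Second, there are no examples with $n\leq3$.
The only rationally inessential closed oriented manifold of dimension $1$ or $2$ is $S^2$.
A rationally inessential $3$-manifold has no aspherical prime summand, since it maps onto each summand with degree one.
Its fundamental group is thus a free product of finite and infinite cyclic groups, hence virtually free.

Finally, by the result of \cite{OAI} no macroscopically large manifold admits a PSC metric.
This applies to $M^n$, as it does to the manifolds of \cite{Ma}, with no spin assumption.

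\section{Further examples}

The groups $\Gamma_m$ may be of independent interest.
For $m=3(6^k-1)/5$ the six complexes in Step 1 are equal, and \eqref{rec} gives $\cd_\Q\Gamma_m\leq(5^k-1)/2$.
The first values are as follows.
$$
\begin{array}{l|cccc}
\cd_\Z\Gamma_m & 3 & 21 & 129 & 777\\ \hline
\text{bound for }\cd_\Q\Gamma_m & 2 & 12 & 62 & 312
\end{array}
$$
The first column matches the example of Bestvina and Mess.
The ratio is below $2/3$ in the second column and below $1/2$ in the third.

The Gromov boundary of a torsion free hyperbolic group $\Gamma$ has covering dimension $\cd_\Z\Gamma-1$ and rational cohomological dimension $\cd_\Q\Gamma-1$ \cite[Cor.~1.4]{BM}.
Hence Lemmas \ref{aspherical}, \ref{cd} and \ref{large} give the following.

\begin{corollary}
For every $m\geq3$ there is a torsion free hyperbolic group whose boundary has covering dimension $m-1$ and rational cohomological dimension at most $2m^\theta-1$.
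\end{corollary}

As far as the groups are concerned, the prime $2$ plays no special role.

\begin{theorem}
For every prime $p$ there are constants $C_p$ and $\theta_p<1$ with the following property.
For every $m\geq3$ there is a torsion free hyperbolic group $\Gamma$ with $\cd_\Z\Gamma=\cd_{\Z_p}\Gamma=m$ and $\cd_{\Z[1/p]}\Gamma\leq C_p\,m^{\theta_p}$.
\end{theorem}

\begin{proof}
In Step 1 replace $P$ by a triangulation of the Moore space $S^1\cup_pD^2$, say with $r$ vertices, and split $m-3$ into $r$ almost equal parts.
Then $\wt H_{m-1}(A_m;\Z_p)\neq0$, and $\lambda_\F(A_m)\leq m$ for every field, as before.
If the characteristic is not $p$, the Moore space is acyclic, and the argument for \eqref{rec} gives $\lambda(m)\leq3+(r-1)\max_i\lambda(m_i)$.
The recursion has depth $\log_rm+O(1)$.
So $\lambda(m)\leq C_p\,m^{\theta_p}$ with $\theta_p=\log(r-1)/\log r$.

In Step 2 use Theorem \ref{exist} for the prime $p$, and let $a$ represent a nonzero class in $\wt H_{m-1}(A_m;\Z_p)$.
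The copies of a simplex of $a$ now coincide in groups of $p$, so $z$ is a mod $p$ cycle.
Its class is nonzero, because it restricts to $[a]$ at a chamber.
The proofs of Lemmas \ref{aspherical} and \ref{cd} do not use property (2) of $Y$, and they apply with $R=\Z$ and $R=\Z[1/p]$.
\end{proof}

The only lower bound we have for the rational dimension in Theorem \ref{main}(2) is the bound $\cd_\Q\pi\geq2$ from \ref{sharp}.
We were not able to settle the following.

\begin{question*}
Is there a number $d$ such that macroscopically large closed manifolds with $\cd_\Q\pi_1\leq d$ exist in arbitrarily high dimensions? Can one take $d=2$?
\end{question*}

\end{document}
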